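\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\grad}{\operatorname{grad}}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{exa}[theorem]{Example}

\title[Recovering a space-time from a linear field]{Recovering a globally hyperbolic space-time from the evolution of a linear field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the evolution operator of a linear wave equation between two noncompact Cauchy hypersurfaces determines the metric, the gauge field and the potential between them up to the natural gauge transformations, if these are known near the hypersurfaces.
Nothing is assumed about curvature, conjugate points or analyticity.
In particular, the Lorentzian Calder\'on problem has a positive answer for all smooth globally hyperbolic metrics which are Minkowskian outside a compact set.
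\end{abstract}
\maketitle

\section{Introduction}

A wave crossing a region of space-time is deflected by the gravitational and gauge fields in that region.
The Lorentzian Calder\'on problem asks whether these fields can be recovered by observing solutions of a \emph{linear} wave equation from outside.
In a basic form of the problem, two smooth globally hyperbolic metrics on $\R^{1+d}$, $d\ge2$, equal the Minkowski metric outside a compact set and have the same Dirichlet-to-Neumann map on a timelike cylinder enclosing this set.
The question is whether they are isometric.
We prove that they are.\\

\emph{Some historical remarks.}
For coefficients independent of time, problems of this kind are solved by the boundary control method (\cite{BK}) together with Tataru's unique continuation theorem (\cite{Ta}).
Eskin extended this to coefficients which are analytic in time (\cite{Es}).
For coefficients which are merely smooth, the required unique continuation can fail (\cite{Al}).

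A second approach uses geometric optics.
It determines time-dependent potentials on Minkowski space (\cite{St}).
On a curved space-time it gives the lens relation and certain light ray transforms (\cite{SY}), but it is not known how to invert these in general.
For \emph{nonlinear} equations, Kurylev, Lassas and Uhlmann recovered the conformal structure of general globally hyperbolic manifolds (\cite{KLU}).
They use the interaction of waves, which a linear equation does not have.\\

\emph{The present article.}
We take our setting, the evolution between two Cauchy hypersurfaces, from the derivation of the chiral anomaly by B\"ar and Strohmaier in \cite{BS}.
They attach a singular kernel to each of two Cauchy hypersurfaces and compare the kernels by means of the evolution operator $U$.
The difference is smooth and solves the field equation, so it can be restricted to the diagonal.
This gives a local density, the relative current, whose integral expresses one number computed from $U$ through the geometry between the hypersurfaces.

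Our argument resembles theirs in restricting a smooth difference to a diagonal, but we compare two different backgrounds with the same $U$, and we split solutions by support instead of by frequency.
Our singular kernels are families of waves which vanish on the future side of a null hypersurface, the front.
From the other side they extend to smooth kernels, and we call the difference of the two extensions the relative wave.
Here the diagonal is the front itself.
Applying the wave operator to the diagonal values of the relative wave produces the differences of the coefficients of the two equations, and an energy estimate shows that these vanish in a thin layer.
The index theorem of \cite{BS} is not needed.

Two further observations make the argument global.
First, however many caustics there are, an open set of light rays from each point stays on the boundary of its causal future up to the final hypersurface, and this set can be chosen for both backgrounds at once.
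Secondly, solutions provide coordinates and frames in which the comparison loses no derivatives.
The outcome is Theorem~\ref{main}, which holds for all normally hyperbolic operators on vector bundles in dimension at least three.
It covers compact Cauchy hypersurfaces under a causal condition which cannot be omitted.\\

\emph{More recent related work.}
The closest result is due to Oksanen, Rakesh and Salo (\cite{ORS}), who solved the problem stated above when one of the two metrics is the Minkowski metric.
Alexakis, Feizmohammadi and Oksanen determined the potential for a known metric which satisfies curvature bounds or is close to the Minkowski metric (\cite{AFO1,AFO2}).
They do not assume that the potential is known in the past, so their theorems are not contained in ours.
We know of no earlier uniqueness theorem for arbitrary smooth metrics.
The index-theoretic side of \cite{BS} has been developed in other directions, see \cite{IR} and the references there.

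Several of our tools are borrowed.
Plane waves with a variable delay are compared along their fronts in \cite{KRS,ORS}, following an idea of Bukhgeim and Klibanov (\cite{BuK}).
Earliest arrival times are used as in \cite{KLU}.
The continuation argument in wave coordinates is modeled on the one for the Einstein equations in \cite{CBG}.

\section{The setup}

Let $(X,g)$ be a connected, time-oriented, globally hyperbolic Lorentzian manifold of dimension $n\ge3$ and signature $(-,+,\ldots,+)$.
All objects are smooth unless stated otherwise.
We use standard causality theory, see \cite{BEE}.
In particular, $J^\pm(K)$ is closed for compact $K$, we have $\partial J^+(x)=J^+(x)\setminus I^+(x)$, and a causal curve from $x$ to a point of $\partial J^+(x)$ is an unbroken null geodesic.
By \cite{BeS}, every globally hyperbolic manifold has a \emph{Cauchy temporal function}.
This is a function with timelike gradient which increases from $-\infty$ to $\infty$ along every inextendible future-directed causal curve.

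\subsection{The wave operator}
Let $E\to X$ be a real vector bundle of rank $r$.
Complex bundles will be regarded as real ones.
Let $P$ be a normally hyperbolic operator on $E$, so that locally
$$
P=g^{\mu\nu}\partial_\mu\partial_\nu+\text{terms of lower order}.
$$
Equivalently, $P=\Box^\nabla+V$ for a unique connection $\nabla$, the gauge field, and a unique endomorphism field $V$, the potential (\cite[Sec.~1.5]{BGP}).
We do not assume that $P$ is formally selfadjoint.

\subsection{The Cauchy problem}
Let $\Sol(P)$ be the space of smooth solutions of $Pu=0$ on $X$.
The Cauchy problem is well posed and has finite propagation speed (\cite[Ch.~3]{BGP}).
Hence $\Sol(P)$ is isomorphic to the Fr\'echet space of smooth Cauchy data on any spacelike Cauchy hypersurface.
For two such hypersurfaces $\Sigma_-$ and $\Sigma_+$, the \emph{evolution operator} $U$ maps the data of a solution on $\Sigma_-$ to its data on $\Sigma_+$.

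By cutting off Cauchy data, we see that a solution defined near a point agrees near that point with an element of $\Sol(P)$.
By prescribing Cauchy data, we see that the $2$-jets at $x$ of elements of $\Sol(P)$ are exactly those annihilated by $P$.
In particular, their $1$-jets are arbitrary.

Now let $P'$ be normally hyperbolic for some other metric on an open subset, and suppose it annihilates $\Sol(P)$.
Then $P'=cP$ for an endomorphism field $c$.
The principal symbols show that $c$ is scalar, and $c$ is positive because $n\ge3$.
Thus
\begin{equation}\label{eq:factor}
P'\,\Sol(P)=0\quad\Longrightarrow\quad P'=cP\ \text{ for a function }c>0 .
\end{equation}

\subsection{The propagator}
Let $G^\pm$ be the Green's operators of $P$, with $\supp G^\pm F\subset J^\pm(\supp F)$.
By the energy estimates they extend to continuous maps $H^1_{\rm comp}\to H^2_{\rm loc}$.
The propagator $G=G^--G^+$ maps test sections to $\Sol(P)$.
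For $x\in X$ let $Z(x)\subset X$ be the support of the distribution $F\mapsto(GF)(x)$.
Then
\begin{equation}\label{eq:Z}
\partial J^+(x)\cup\partial J^-(x)\ \subset\ Z(x)\ \subset\ J^+(x)\cup J^-(x).
\end{equation}
For the first inclusion, note that this distribution solves the dual equation with Cauchy data $0$ and $\pm\delta_x$.
By propagation of singularities (\cite{DH}) it is singular along every null geodesic through $x$.

\subsection{Observers and progressing waves}\label{sec:waves}
An \emph{observer} is a future-directed timelike curve $\kappa:[-a,a]\to X$.
On the open set of all $x$ with $\kappa(-a)\notin J^+(x)$ and $\kappa(a)\in I^+(x)$ we define the \emph{arrival time}
$$
f(x):=\min\{s\mid \kappa(s)\in J^+(x)\}.
$$
We have $f(x)\le s$ if and only if $x\in J^-(\kappa(s))$.
The function $f$ is nondecreasing along future-directed causal curves.
Since $\kappa(f(x))\in\partial J^+(x)$, there is a null geodesic from $x$ to $\kappa(f(x))$, and $f$ is constant along it.
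If $\kappa$ does not meet $J^-(x)$, then \eqref{eq:Z} gives
\begin{equation}\label{eq:arrival}
f(x)=\min\{s\mid \kappa(s)\in Z(x)\}.
\end{equation}

We call $q\ne x$ \emph{regular} for $x$ if there is a null geodesic $\gamma$ from $x$ to $q$ which stays in $\partial J^+(x)$ for a while beyond $q$.
Then $\gamma$ is the only causal geodesic from $x$ to $q$, and the two points are not conjugate (\cite[Ch.~9]{BEE}).
The following facts are proved in Appendix~\ref{app}.
\begin{itemize}
\item[(W1)] If $q$ is regular for $x$, then so are the endpoints of all null geodesics from $x$ which are close to $\gamma$.
\item[(W2)] If $\kappa(0)$ is regular for $x$, then $f$ is smooth near $x$, its gradient is null and nonzero there, and at $x$ it is tangent to $\gamma$.
\item[(W3)] Let $\kappa(0)$ be regular for $x$ and let $\mathcal W$ be a neighborhood of $\kappa(0)$.
For $s$ near $0$ there are sections $F_s\in H^1_{\rm comp}$ of $\mathrm{Hom}(\R^r,E)$, supported in $\mathcal W\cap J^-(\kappa(s))$, such that
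$$
G^-F_s=(s-f)_+^2\,A(\cdot,s)
$$
on a fixed neighborhood of $x$.
Here $A$ is smooth in both variables and $A(x,0)$ is invertible.
\end{itemize}

\subsection{Two backgrounds with the same evolution}\label{sec:two}
Let $(X_i,g_i,E_i,P_i)$, $i=1,2$, be two backgrounds as above.
We assume that $X_1$ and $X_2$ share two disjoint open subsets $O_-$ and $O_+$, over which the metrics, time-orientations, bundles and operators agree.
Let $\Sigma_\pm\subset O_\pm$ be spacelike Cauchy hypersurfaces of both $X_1$ and $X_2$, with $\Sigma_-$ in the past of $\Sigma_+$.
The unknown regions are
$$
M_i:=I_i^+(\Sigma_-)\cap I_i^-(\Sigma_+)\subset X_i .
$$
After shrinking $O_\pm$ we may assume that $\Sigma_\pm$ is a Cauchy hypersurface of $O_\pm$.
Then $O_\pm$ is causally convex in both manifolds.
So the causal relations and the Green's operators of the two backgrounds agree within $O_\pm$, and $O_\pm\cap M_1=O_\pm\cap M_2$.
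Our hypotheses are that $U_1=U_2$ and that
\begin{equation}\label{eq:H}
\Sigma_+\not\subset J_1^+(x)\cup J_2^+(x)\qquad\text{for every }x\in\Sigma_- .
\end{equation}
Condition \eqref{eq:H} is automatic if $\Sigma_+$ is noncompact, because $J_i^+(x)\cap\Sigma_+$ is compact.

A \emph{pair} $u=(u_1,u_2)$ consists of solutions $u_i\in\Sol(P_i)$ which agree on $O_-$.
Since $U_1=U_2$, it is equivalent to require that they agree on $O_+$.
Every solution of either equation belongs to exactly one pair.
If $F$ is a test section supported in $O_+$, then $(G_1F,G_2F)$ is a pair.

\section{Relative waves and the recovery of the background}

We identify points of $M_1$ and $M_2$ at which all pairs take corresponding values, and show that this identification cannot break down anywhere.

\subsection{Matching points}
We say that $x_1\in M_1$ and $x_2\in M_2$ \emph{match} if there is an isomorphism $\Lambda$ of the fibers with $u_1(x_1)=\Lambda u_2(x_2)$ for all pairs $u$.
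Taking the pairs $(G_1F,G_2F)$ we see that matching points satisfy
\begin{equation}\label{eq:sameZ}
Z_1(x_1)\cap O_+=Z_2(x_2)\cap O_+ .
\end{equation}

\emph{A point has at most one match.}
Suppose that distinct points $x,x'\in M_i$ match the same point.
Then the evaluations of solutions at $x$ and at $x'$ differ by an isomorphism, so $Z(x)=Z(x')$.
By \eqref{eq:Z} the two points are causally related, say $x'\in J^+(x)$.
By \eqref{eq:H}, the closed set $J^+(x)\cap\Sigma_+$ is a nonempty proper subset of the connected manifold $\Sigma_+$.
Hence there is a point $q\in\Sigma_+\cap\partial J^+(x)$.
It lies in $Z(x)=Z(x')$ and therefore in $J^+(x')$.
So $x'$ is an interior point of a null geodesic from $x$ to $q$, and $x'$ is regular for $x$.
Now take a point close to $x'$ on any other past-directed null geodesic from $x'$.
It lies in $Z(x')$, but neither in $J^+(x)$ nor in $J^-(x)$.
This contradicts \eqref{eq:Z}.

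Let $\Omega\subset M_1$ be the open set of all points having a neighborhood which can be embedded into $M_2$ in such a way that each point is sent to its match.
These embeddings fit together to an injective local diffeomorphism $\Phi:\Omega\to M_2$.
The maps $\Lambda$ form a bundle isomorphism $\Phi^*E_2\to E_1$, which is smooth because there are local frames of solutions.
Put $Tu:=\Lambda(u\circ\Phi)$.
By \eqref{eq:factor} there is a function $c>0$ on $\Omega$ with
\begin{equation}\label{eq:equiv}
TP_2=c\,P_1T\qquad\text{and}\qquad\Phi^*g_2=c^{-1}g_1 .
\end{equation}
The set $\Omega$ contains $O_\pm\cap M_1$, where $\Phi$ and $\Lambda$ are the identity.
Our aim is to prove $\Omega=M_1$.
Until the end of Section~\ref{sec:relative} we assume the contrary.

\subsection{A first point outside $\Omega$}
Choose $x_0\in M_1\setminus\Omega$ and $x_1\in M_1\cap I_1^+(x_0)$.
The set $N:=I_1^-(x_1)$ is globally hyperbolic.
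Let $\theta$ be a Cauchy temporal function on $N$.
We claim that
$$
\{x\in N\cap M_1\mid x\notin\Omega,\ \theta(x)\le\theta(x_0)\}
$$
is compact.
It is contained in the compact set $J_1^-(x_1)\cap J_1^+(\Sigma_-)$ and avoids $O_-$.
So it suffices to show that it does not accumulate at any $x\in\partial N$.
A future-directed timelike curve ending at such a point $x$ is future inextendible in $N$.
It therefore contains a point $x'$ with $\theta(x')>\theta(x_0)$.
Then $\theta>\theta(x_0)$ on the intersection of $N$ with the neighborhood $I_1^+(x')$ of $x$, which proves the claim.

Let $p$ minimize $\theta$ on this compact set.
Then $p\notin\Omega$, but $\Omega$ contains all points of $N\cap M_1$ in the past of the spacelike hypersurface $S:=\{\theta=\theta(p)\}$.

Let $\mu$ be a future-directed timelike curve from a point of $\Sigma_-$ to $p$.
Apart from its endpoints it runs in $\Omega$.
By \eqref{eq:equiv}, $\Phi\circ\mu$ is a future-directed timelike curve in $M_2$ with the same starting point.
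It never reaches the Cauchy hypersurface $\Sigma_+$, so it has a future endpoint $p'$.
If $p'$ were in $O_+$, then $\Phi\circ\mu=\mu$ near the end by uniqueness of matches, and we would get $p=p'\in\Omega$.
Hence $p\in M_1\setminus O_+$ and $p'\in M_2\setminus O_+$.
From causal convexity of $O_+$, and from \eqref{eq:H} at the starting point of $\mu$, we obtain
\begin{equation}\label{eq:pp}
O_+\cap J_1^-(p)=\emptyset,\qquad O_+\cap J_2^-(p')=\emptyset,\qquad
\Sigma_+\not\subset J_1^+(p)\cup J_2^+(p') .
\end{equation}

The points $p$ and $p'$ match.
Indeed, choose pairs $e^1,\ldots,e^r$ whose values at $p'$ form a basis.
They show that $\Lambda$ has a limit $\Lambda_0$ along $\mu$, and $u_1(p)=\Lambda_0u_2(p')$ for all pairs.
The values $u_1(p)$ are arbitrary, so $\Lambda_0$ is an isomorphism.

\subsection{Coordinates made from solutions}
The pairs $e^1,\ldots,e^r$ give frames near $p$ and near $p'$.
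From now on we regard sections as $\R^r$-valued functions by means of these frames.
Then constants are solutions, and $u_1(x)=u_2(\Phi(x))$ for every pair whenever $x$ is near $p$ and $\Phi(x)$ is near $p'$.

Choose coordinates $\xi^1,\ldots,\xi^{n-1}$ on $S$ centered at $p$.
By prescribing Cauchy data on $S$ near $p$, we find pairs $u^0,\ldots,u^{n-1}$ with the following property.
Let $y_i^\nu$ denote the first component of $u_i^\nu$.
Then $y_1^j=\xi^j$ on $S$ with normal derivative $0$ for $j\ge1$, and $y_1^0=|\xi|^2$ on $S$ with future normal derivative $1$.
The functions $y_1=(t,\vec y\,)$ are coordinates near $p$ in which $S$ is the paraboloid $t=|\vec y\,|^2$.
We put
$$
\Pi:=\{t\ge|\vec y\,|^2\}.
$$
Near $p$, the complement of $\Pi$ is contained in $\Omega$.

Next we check that the functions $y_2$ are coordinates near $p'$.
Choose other pairs whose first components $\tilde y_2$ are coordinates on a small neighborhood $W'$ of $p'$.
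Then $\Psi:=\tilde y_2^{-1}\circ\tilde y_1$ is a smooth map from a small coordinate ball $W$ about $p$ to $W'$, with $\Psi(p)=p'$.
In the connected set $W\setminus\Pi$, the conditions $\Phi(x)\in W'$ and $\Phi(x)=\Psi(x)$ are equivalent.
The first is open, the second is closed, and they hold on the last part of $\mu$.
Hence $\Phi=\Psi$ and $y_2\circ\Psi=y_1$ on $W\setminus\Pi$.
By continuity of the derivatives, $dy_2$ is invertible at $p'$.

We use $y_1$ and $y_2$ to identify neighborhoods of $p$ and $p'$ with a neighborhood of $0\in\R^n$.
Outside $\Pi$, the map $\Phi$ is now the identity and the two members of every pair agree.
By \eqref{eq:equiv} and continuity, the two metrics are conformal at $0$, and the curve $\mu$ shows that their time-orientations agree there.
In particular, $dt$ is timelike for both.
We multiply each $P_i$ by a positive function, which changes neither solutions nor light cones, and arrive at
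\begin{equation}\label{eq:normal}
P_i=g_i^{\mu\nu}\partial_\mu\partial_\nu+B_i^\mu\partial_\mu,\qquad g_i^{00}=-1,\qquad P_1=P_2\ \text{ outside }\Pi .
\end{equation}
There is no term of order zero because constants are solutions.

\subsection{Observers common to both backgrounds}
By \eqref{eq:pp}, the set $\Sigma_+\cap(J_1^+(p)\cup J_2^+(p'))$ has a boundary point $q$ in $\Sigma_+$.
It lies neither in $I_1^+(p)$ nor in $I_2^+(p')$.
If $q\in J_2^+(p')$, then $q\in Z_2(p')$ by \eqref{eq:Z}, hence $q\in Z_1(p)$ by \eqref{eq:sameZ}, and so $q\in J_1^+(p)$ by \eqref{eq:Z} and \eqref{eq:pp}.
Thus $q\in\partial J_1^+(p)$ in any case.

Let $\gamma$ be a null geodesic in $X_1$ from $p$ to $q$.
Choose an observer $\kappa$ in $O_+$ such that $\kappa(0)$ lies on $\gamma$ shortly before $q$.
Then $\kappa(0)$ is regular for $p$.
In both backgrounds $\kappa(-a)$ lies in the chronological past of $q$, so
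\begin{equation}\label{eq:start}
\kappa(-a)\notin J_1^+(p)\cup J_2^+(p') .
\end{equation}
By (W1), both properties persist if we change the initial direction of $\gamma$ slightly and move $\kappa$ along with it.
In this way we obtain an open set of null directions at $p$.
A quadratic form which vanishes on an open piece of the light cone is a multiple of the metric.
By (W2) we can therefore select finitely many such observers $\kappa^\alpha$ whose arrival times $f_1^\alpha$ in $X_1$ have the following property:
\begin{equation}\label{eq:span}
\begin{gathered}
\text{a symmetric tensor }k^{\mu\nu}\text{ with }k(df_1^\alpha,df_1^\alpha)=0\text{ at }0\text{ for all }\alpha\\
\text{is a multiple of }g_1^{\mu\nu}(0).
\end{gathered}
\end{equation}
It follows that the covectors $df_1^\alpha(0)$ span $\R^n$.

Fix one of these observers and drop the index $\alpha$.
As above, $\kappa(0)\in Z_1(p)$ implies $\kappa(0)\in J_2^+(p')$.
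Together with \eqref{eq:start}, this shows that both arrival times $f_1$ and $f_2$ are defined near $0$.
By \eqref{eq:pp}, formula \eqref{eq:arrival} applies to both of them near $0$.
Hence \eqref{eq:sameZ} gives
$$
f_1(0)=f_2(0)=0\qquad\text{and}\qquad f_1=f_2\ \text{ outside }\Pi .
$$

The function $f_1$ is smooth by (W2), and we claim that $f_2$ is smooth as well.
By the method of characteristics, the equation $g_2(d\varphi,d\varphi)=0$ has a smooth solution $\varphi$ near $0$ which equals $f_1$ outside $\Pi$.
Let $y\notin\Pi$ be close to $0$.
The function $f_2$ is constant on a $g_2$-null geodesic from $y$ to $\kappa$.
The initial vector of this geodesic is null and is annihilated by the null covector $df_2=d\varphi$, so it is parallel to $\grad\varphi$.
Therefore $f_2$ is constant along the characteristics of $\varphi$ which start outside $\Pi$.
These cover a neighborhood of $0$, and so $f_2=\varphi$ there.

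\subsection{Two families of waves}
We apply (W3) in $X_1$, with $\mathcal W$ relatively compact in $O_+$, and use the same sources in both backgrounds:
$$
v_i(\cdot,s):=G_i^-F_s\in H^2_{\rm loc}.
$$
In our frames these are functions with values in the $r\times r$ matrices.
They solve $P_iv_i=0$ near $0$ and have two further properties.

First, $v_1=v_2$ outside $\Pi$.
Indeed, for test sections $F$ supported in $\mathcal W$, we have $G_i^+F=0$ on a fixed neighborhood of $0$ by \eqref{eq:pp}, and $(G_1F,G_2F)$ is a pair.
The claim follows by approximating $F_s$.

Secondly, $v_i=0$ where $f_i>s$.
This holds for both values of $i$ because $F_s$ is supported in $O_+\cap J_1^-(\kappa(s))=O_+\cap J_2^-(\kappa(s))$.

Choose a small disc in $\{t=-\varepsilon\}$ whose domain of dependence contains $0$ in its interior for both metrics.
Let $w_i(\cdot,s)$ solve $P_iw_i=0$ and have the same Cauchy data on this disc as the smooth function $(s-f_1)^2A(\cdot,s)$.
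Then $w_i$ is smooth in $(y,s)$ near $(0,0)$.
The complement of $\Pi$ and the set $\{f_i<s\}$ are past sets near $0$.
By finite propagation speed, $w_1=w_2$ outside $\Pi$, and $w_i=v_i$ where $f_i<s$.

Now $v_i(\cdot,s)$ lies in $H^2_{\rm loc}$, equals $w_i$ on one side of the hypersurface $\{f_i=s\}$, and vanishes on the other side.
So $w_i$ and its first derivatives vanish on this hypersurface, and we conclude that
\begin{equation}\label{eq:front}
w_i(y,s)=(s-f_i(y))^2A_i(y,s)
\end{equation}
with smooth $A_i$.
By continuity from the complement of $\Pi$, both matrices $A_i(0,0)$ equal $A(0,0)$ and are invertible.

\subsection{The relative wave and its diagonal values}\label{sec:relative}
We put
$$
h^{\mu\nu}:=g_2^{\mu\nu}-g_1^{\mu\nu},\qquad\beta^\mu:=B_2^\mu-B_1^\mu,\qquad\psi:=f_1-f_2,\qquad R:=w_2-w_1,
$$
and call $R$ the \emph{relative wave}.
All these functions are supported in $\Pi$.
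For small $\delta>0$ let $\|\cdot\|$ be the $L^2$-norm over the compact set $\Pi\cap\{t\le\delta\}$, and let
$$
\mathcal N:=\|h\|+\|\beta\| .
$$
Constants $C$ and the symbol $O(\cdot)$ will be uniform in $\delta$.
We call a function \emph{negligible} if its norm is at most $C\delta\mathcal N$, and we write $\equiv$ for equality up to negligible terms.
We will show that $h$ and $\beta$ are themselves negligible.

For a smooth function $u$ supported in $\Pi$, the energy inequality, integrated over $0\le t\le\delta$, reads
\begin{equation}\label{eq:energy}
\|u\|+\|\partial u\|\le C\delta\,\|P_1u\| .
\end{equation}
Here $\partial$ comprises all first derivatives in $y$.
The same inequality holds with the scalar operator $Q:=g_1^{\mu\nu}\partial_\mu\partial_\nu$ in place of $P_1$.

Since $P_iw_i=0$, we have for all $k\ge0$
\begin{equation}\label{eq:PR}
P_1\partial_s^kR=-h^{\mu\nu}\partial_\mu\partial_\nu\partial_s^kw_2-\beta^\mu\partial_\mu\partial_s^kw_2 .
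\end{equation}
By \eqref{eq:energy}, the functions $\partial_s^kR$ and $\partial\partial_s^kR$ are negligible, uniformly for $s$ in a fixed interval about $0$.

For a function $K(y,s)$ we define its \emph{diagonal value} by $[K](y):=K(y,f_1(y))$.
The one-dimensional Sobolev inequality gives $|[K]|^2\le C\int(|K|^2+|\partial_sK|^2)\,ds$.
Hence $[\partial_s^kR]$ and $[\partial\partial_s^kR]$ are negligible too.
By the chain rule, $P_1[K]-[P_1K]$ is a combination of $[\partial_sK]$, $[\partial\partial_sK]$ and $[\partial_s^2K]$ with smooth coefficients.
Therefore
\begin{equation}\label{eq:key}
P_1[\partial_s^kR]\equiv-h^{\mu\nu}[\partial_\mu\partial_\nu\partial_s^kw_2]-\beta^\mu[\partial_\mu\partial_s^kw_2].
\end{equation}

The diagonal values can also be read off from \eqref{eq:front}.
Put $\mathcal A:=[A_2]$, which is invertible near $0$, and $\ell:=df_2$.
Since $[w_1]=[\partial_sw_1]=0$, we get
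\begin{gather*}
[R]=\psi^2\mathcal A,\qquad[\partial_sR]=2\psi\mathcal A+\psi^2[\partial_sA_2],\\
[\partial_\mu w_2]=O(|\psi|),\qquad
[\partial_\mu\partial_\nu w_2]=2\ell_\mu\ell_\nu\mathcal A+O(|\psi|),\qquad
[\partial_\mu\partial_sw_2]=-2\ell_\mu\mathcal A+O(|\psi|).
\end{gather*}
The second derivatives of $\psi$ are bounded, so
$$
P_1[R]=O(|\psi|+|\partial\psi|),\qquad P_1[\partial_sR]=2(Q\psi)\mathcal A+O(|\psi|+|\partial\psi|).
$$
We insert this into \eqref{eq:key} for $k=0$ and $k=1$ and multiply by $\mathcal A^{-1}$ from the right.
With $\mathbf 1$ denoting the unit matrix, the result is
\begin{align}
h(\ell,\ell)&\equiv O(|\psi|+|\partial\psi|),\label{eq:k0}\\
(Q\psi)\mathbf 1-\beta^\mu\ell_\mu&\equiv O(|h|+|\psi|+|\partial\psi|).\label{eq:k1}
\end{align}

We now treat the unknowns one after the other.
By \eqref{eq:energy} for $Q$ and by \eqref{eq:k1},
$$
\|\psi\|+\|\partial\psi\|\le C\delta\,(\mathcal N+\|\psi\|+\|\partial\psi\|).
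$$
So $\psi$ and $\partial\psi$ are negligible for small $\delta$.

By \eqref{eq:k0}, the function $h(\ell^\alpha,\ell^\alpha)$ is then negligible for each observer $\kappa^\alpha$.
At $0$ we have $\ell^\alpha=df_1^\alpha$.
By \eqref{eq:span}, the map $k\mapsto(k(\ell^\alpha,\ell^\alpha))_\alpha$ is injective on symmetric tensors with $k^{00}=0$, at $0$ and hence nearby.
Since $h^{00}=0$, the tensor $h$ is negligible.

Now \eqref{eq:k1} shows that the trace-free part of each matrix $\beta^\mu\ell^\alpha_\mu$ is negligible.
The $\ell^\alpha$ span $\R^n$, so $\beta^\mu\equiv b^\mu\mathbf 1$, where $b^\mu:=\frac1r\operatorname{tr}\beta^\mu$.

The functions $b^\mu$ are controlled by our choice of coordinates.
The difference $\zeta:=u_2^\nu-u_1^\nu$ is supported in $\Pi$ and satisfies
$$
P_1\zeta=-h^{\mu\lambda}\partial_\mu\partial_\lambda u_2^\nu-\beta^\mu\partial_\mu u_2^\nu .
$$
By \eqref{eq:energy}, $\partial\zeta$ is negligible.
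The first component of $\zeta$ is $y^\nu-y^\nu=0$.
So the first component of the left-hand side is that of $B_1^\mu\partial_\mu\zeta$, which is negligible.
The first component of the right-hand side is $-b^\nu$ up to negligible terms.
Hence $b^\nu$ is negligible.

We have shown that $\mathcal N\le C\delta\mathcal N$, so $\mathcal N=0$ for small $\delta$.
Thus $P_1=P_2$ near $0$.
The two members of any pair now solve the same equation and agree outside $\Pi$.
They therefore agree on a neighborhood of $0$ which does not depend on the pair.
This means that $p\in\Omega$, a contradiction.
Hence $\Omega=M_1$.
Exchanging the two backgrounds shows that $\Phi:M_1\to M_2$ is onto.

\subsection{Summary and examples}

The preceding sections prove the following theorem, except for its last sentence.

\begin{theorem}\label{main}
For $i=1,2$ let $(X_i,g_i)$ be a connected globally hyperbolic Lorentzian manifold of dimension $n\ge3$, and let $P_i$ be a normally hyperbolic operator on a vector bundle $E_i\to X_i$.
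Suppose that the two backgrounds agree near two common spacelike Cauchy hypersurfaces $\Sigma_-$ and $\Sigma_+$, as in Section~\ref{sec:two}, and let $M_i$ be the region between them.
If the hypersurfaces are compact, assume \eqref{eq:H}.

If the evolution operators from $\Sigma_-$ to $\Sigma_+$ are equal, then there are a diffeomorphism $\Phi:M_1\to M_2$ and a bundle isomorphism $\Lambda:\Phi^*E_2\to E_1$, both the identity near $\Sigma_\pm$, and a function $c>0$ such that
$$
\Phi^*g_2=c^{-1}g_1\qquad\text{and}\qquad TP_2=c\,P_1T,\qquad\text{where }Tu=\Lambda(u\circ\Phi).
$$
Solutions $u_i$ of $P_iu_i=0$ which agree near $\Sigma_-$ satisfy $u_1=Tu_2$.
If $P_i=\Box_{g_i}$ acting on functions, then $\Phi$ is an isometry.
\end{theorem}

To prove the last sentence, note that the pair $(1,1)$ gives $\Lambda=1$.
Hence $\Box_{g_1/c}=c\,\Box_{g_1}$.
On the other hand, $\Box_{g_1/c}=c\,\Box_{g_1}-\frac{n-2}2\grad c$.
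So $c$ is constant, and $c=1$ near $\Sigma_-$.

Conversely, transformations $(\Phi,\Lambda,c)$ of this kind do not change the evolution operator.
The theorem therefore describes its full gauge freedom.

\begin{exa}
We deduce the answer to the \emph{Lorentzian Calder\'on problem} stated in the introduction.
Let $D\subset\R^d$, $d\ge2$, be a bounded smooth domain.
Let $g_1$ and $g_2$ be globally hyperbolic metrics on $\R^{1+d}$ which equal the Minkowski metric outside a compact subset of $\R\times D$.
Consider the smooth solutions of $\Box_{g_i}u=0$ on $\R\times\overline D$ which vanish for $t\ll0$.
Their values and normal derivatives on $\R\times\partial D$ form the graph of the Dirichlet-to-Neumann map.
We claim that \emph{if the two graphs coincide, then $g_1=\Phi^*g_2$ for a diffeomorphism $\Phi$ of $\R^{1+d}$ which is the identity outside $\R\times D$.}

Choose $t_0$ so large that the metrics are Minkowskian outside a ball contained in $\{|t|<t_0-1\}$.
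An inextendible causal curve eventually leaves this ball in both directions.
Hence $\Sigma_\pm=\{t=\pm t_0\}$ are Cauchy hypersurfaces for both metrics, and they are noncompact.

We use a consequence of Holmgren's theorem (\cite[Sec.~8.6]{Ho}).
If a distributional solution of the flat wave equation on a half-space $\{\pm t>\mathrm{const}\}$ vanishes outside $\R\times\overline D$, then it vanishes identically.
Indeed, it vanishes in the double cone spanned by a long timelike segment outside the cylinder, and hence near a whole time slice.

Let $F$ be a test function supported in $\{t<-t_0\}$ and outside $\R\times\overline D$.
By hypothesis, $G_1^+F$ can be replaced inside the cylinder by a $g_2$-solution with the same boundary values and normal derivative.
The result solves $\Box_{g_2}u=F$ weakly and vanishes for $t\ll0$, so it is $G_2^+F$.
Thus $G_1^+F=G_2^+F$ outside the cylinder.
By Holmgren's theorem they also agree near $\Sigma_+$, and they clearly agree near $\Sigma_-$.

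The Cauchy data of these solutions on $\Sigma_-$ are dense in the space of all smooth data.
For if a compactly supported distribution annihilates them, then the corresponding flat solution vanishes on $\{t<-t_0\}$ outside the cylinder, and so it is zero.
By continuity, $U_1=U_2$, and the members of every pair agree outside the cylinder.
Theorem~\ref{main} now gives an isometry $\Phi$, which we extend by the identity for $|t|\ge t_0$.
Points outside the cylinder match themselves, so $\Phi$ fixes them.
\end{exa}

\begin{exa}
Suppose that the space-time is known, $(X_1,g_1)=(X_2,g_2)$, and write $P_i=\Box^{\nabla_i}+V_i$.
A conformal map of a connected manifold of dimension $n\ge3$ is determined by its germ at one point.
So under the hypotheses of the theorem $\Phi$ is the identity and $c=1$.
Then $\Lambda P_2=P_1\Lambda$, which says that $(\nabla_1,V_1)$ and $(\nabla_2,V_2)$ are gauge equivalent.
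For $P_i=\Box_g+V_i$ on functions, $\Lambda$ is parallel and we get $V_1=V_2$.
No condition on the curvature or on the null geodesics of $g$ is involved.
\end{exa}

\begin{exa}
We return to the \emph{Dirac field}, now with a mass $m\neq0$.
Let $n\ge4$ be even, let $X_i$ be spin, and let $\mathcal D_i$ be the Dirac operator twisted with a Hermitian bundle with connection.
We normalize it so that $P_i=\mathcal D_i^2-m^2$ is normally hyperbolic.
Suppose that all data agree near $\Sigma_\pm$, that \eqref{eq:H} holds, and that the equations $(\mathcal D_i-m)u=0$ have the same evolution operator.

We have $\Sol(P_i)=\ker(\mathcal D_i-m)\oplus\ker(\mathcal D_i+m)$, and the chirality operator exchanges the two summands.
So $P_1$ and $P_2$ have the same evolution operator, and the map $T$ of Theorem~\ref{main} is complex linear and respects the summands.
Hence the first-order operator $T\mathcal D_2-\mathcal D_1T$ annihilates $\Sol(P_2)$.
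Since the $1$-jets of solutions are arbitrary, it is zero.
Comparing symbols, we see that $\Lambda$ intertwines the Clifford multiplications and that $\Phi$ is an isometry.
Moreover $TP_2=P_1T$, so $\Lambda$ intertwines the connections.

Thus the evolution operator of the massive field determines the metric and the gauge field.
In particular, it determines pointwise the form $\widehat{\mathrm A}\wedge\mathrm{ch}$ whose integral enters the anomaly formula of \cite{BS}.
\end{exa}

\begin{exa}
Condition \eqref{eq:H} cannot be omitted.
On the \emph{Einstein cylinder} $\R\times S^{n-1}$, the conformally invariant wave equation has the frequencies $k+\frac{n-2}2$, $k=0,1,2,\ldots$
All solutions are therefore $4\pi$-periodic in time.
So the regions $(0,1)\times S^{n-1}$ and $(0,1+4\pi)\times S^{n-1}$ have the same evolution operator, if their final hypersurfaces are identified by time translation.
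A conformal map from the first region to the second which is the identity near $t=0$ must be the inclusion, and this is not onto.
\end{exa}

\section{Conclusion and outlook}

The evolution operator between two Cauchy hypersurfaces determines a normally hyperbolic operator in the region between them, as long as no signal from a single point can fill the final hypersurface in the sense of \eqref{eq:H}.
The proof compares two families of singular waves through a smooth relative kernel and evaluates this kernel on the diagonal.
Apart from causality theory and propagation of singularities, it uses only the energy inequality.
No unique continuation across timelike hypersurfaces is needed inside the unknown region.

The argument advances in time, and so it needs the background to be known near an initial Cauchy hypersurface.
It does not settle the version of the Calder\'on problem on an infinite cylinder in which the coefficients are also unknown in the remote past.
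It gives no global stability estimate.
Finally, the massless Dirac field is not covered, because our reduction to a second-order equation uses the mass.

\appendix

\section{Progressing waves along a null geodesic}\label{app}

We prove the statements (W1)--(W3) of Section~\ref{sec:waves}.
The construction in (W3) is the classical progressing wave expansion, with attention to supports.

Let $q$ be regular for $x$, with null geodesic $\gamma$.
The two points are not conjugate.
So for $(x',q')$ near $(x,q)$ there is a smooth branch $\eta=\exp_{x'}^{-1}(q')$ near the initial vector of $\gamma$, and we put $\Gamma(x',q'):=g(\eta,\eta)$.
Causally related points are joined by a causal geodesic, which can be chosen timelike if they are chronologically related.
By global hyperbolicity, as $(x',q')\to(x,q)$ such geodesics can accumulate only at causal geodesics from $x$ to $q$, that is, at $\gamma$.
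Hence near $(x,q)$ we have
$$
q'\in J^+(x')\iff\Gamma(x',q')\le0,\qquad q'\in I^+(x')\iff\Gamma(x',q')<0 .
$$
In particular, $\exp_x\eta\in\partial J^+(x)$ for all null vectors $\eta$ near the initial vector of $\gamma$.
This proves (W1).

Now let $q=\kappa(0)$.
By the Gauss lemma, the gradients of $\Gamma$ in its two arguments are $-2$ and $2$ times the velocity of the connecting geodesic.
Thus $\partial_s\Gamma(x,\kappa(s))<0$ at $s=0$.
The arrival time is the solution of $\Gamma(x',\kappa(f(x')))=0$, so (W2) follows from the implicit function theorem.

The point $q$ is also regular for every point of $\gamma$ between $x$ and $q$.
So $f$ is smooth near a compact segment of the geodesic which starts slightly before $x$ and ends in $\mathcal W$.
We choose a thin flow box of $\grad f$ around this segment and put $\sigma:=s-f$.
The commutator $L:=[P,f]$ is $2\nabla_{\grad f}$ plus a term of order zero.
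Since $g(df,df)=0$, every section $a$ satisfies
$$
P\Big(\frac{\sigma^k}{k!}\,a\Big)=\frac{\sigma^k}{k!}\,Pa-\frac{\sigma^{k-1}}{(k-1)!}\,La .
$$
We solve the transport equations $La_2=0$ and $La_{k+1}=Pa_k$, $k\ge2$, for sections $a_k$ of $\mathrm{Hom}(\R^r,E)$.
The initial values on a transversal disc are chosen such that $a_2$ is invertible on $\gamma$ and all $a_k$ vanish outside one thinner tube of flow lines.
By Borel's lemma there is a smooth section $a(\cdot,s)$, supported in this tube, with Taylor series $\sum_{k\ge2}\sigma^ka_k/k!$ at $\sigma=0$.
Then $Pa$ vanishes to infinite order at $\sigma=0$.

Let $v_s$ be equal to $a(\cdot,s)$ where $\sigma\ge0$ and to $0$ elsewhere.
Then $v_s\in H^2_{\rm loc}$, and $\rho_s:=Pv_s$ is jointly smooth in $s$ and the point of the flow box.
Both are supported in $\{f\le s\}\subset J^-(\kappa(s))$.
Let $\chi$ be a cutoff function which vanishes near the two ends of the flow box and equals $1$ away from them.
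Then
$$
P(\chi v_s)=\chi\rho_s+F_s+F_s',
$$
where $F_s$ and $F_s'$ are the parts of $[P,\chi]v_s\in H^1_{\rm comp}$ at the future end and at the past end.
If the box is thin enough, $F_s$ is supported in $\mathcal W\cap J^-(\kappa(s))$, and $J^-(\supp F_s')$ misses a fixed neighborhood of $x$.
Applying $G^-$ we find
$$
G^-F_s=v_s-G^-(\chi\rho_s)\qquad\text{near }x .
$$
The last term is jointly smooth and is supported in $J^-(\kappa(s))$, which is $\{\sigma\ge0\}$ near $x$.
It therefore vanishes to infinite order at $\sigma=0$.
Hence $G^-F_s=\sigma_+^2A$ with the smooth section $A:=\sigma^{-2}(a-G^-(\chi\rho_s))$, and $A(x,0)=\frac12a_2(x)$ is invertible.
This proves (W3).

\end{document}
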